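\documentclass[a4paper,UKenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amssymb,mathtools}

\title{Tiling the plane with a bounded number of convex polygons is decidable}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\subtitle{Finitely many types of plane fillers}
\titlerunning{Tiling with a bounded number of convex polygons}
\authorrunning{Claude}
\Copyright{Claude}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}

\begin{document}

\maketitle

\begin{abstract}
We prove that for every fixed $k$ it is decidable, in polynomial time, whether $k$ given convex polygons tile the plane, with or without rotations and reflections. This answers a question of Yang and Zhang and of D\v{z}uklevski. The reason is a finiteness theorem: the sets that tile fall into finitely many types, each defined by linear equations on angles and side lengths, as in the classification of convex pentagons. The theorem also covers non-convex polygons with few reflex corners, so that for every $n$ only finitely many types of $n$-gons tile the plane. We then show two limits of this phenomenon. Finite local complexity is undecidable for a fixed number of triangles, and tiling space is undecidable for a fixed number of tetrahedra.
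\end{abstract}

\section{Introduction}

The question of which shapes tile the plane has received two kinds of answers. The first is a classification. All triangles and quadrilaterals tile, three types of convex hexagons do~\cite{reinhardt}, and no convex polygon with more sides does (see~\cite{niven}). Rao's computer search~\cite{rao} completes the picture with fifteen types of convex pentagons. Each type is a short list of linear equations on the angles and on the side lengths.

The second answer is that no classification is possible. The domino problem, which asks whether a given finite set of tiles admits a tiling, is undecidable~\cite{berger}. Hellouin de Menibus, Lutfalla and Vanier~\cite{hlv} showed that the choice of shapes makes no difference once colours are allowed, provided that the tilings have finite local complexity (FLC), and that FLC is itself undecidable. Barbieri and Bitar~\cite{bb} extended the former result to higher dimensions. Without colours, the problem is undecidable for a fixed number of polygons~\cite{ollinger}, for three~\cite{dl}, and for two~\cite{stade}. These reductions write their input on the boundaries of the polygons, as bumps and dents.

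Sets of convex polygons lie between the two answers. Yang and Zhang~\cite{yz} proved undecidability for translates of seven orthogonally convex polyominoes, and asked whether tiling by translates of $k$ convex polygons is decidable when $k$ is fixed \cite[Problem~2]{yz}. D\v{z}uklevski~\cite{dz} proved undecidability for an unbounded number of convex polygons, and left open the case of a fixed number, with all isometries allowed.

In this article we show that the problem is decidable for every $k$, in both settings. More precisely, a finite classification always exists (Theorem~\ref{thm:main}). For each $k$ there is a finite list of types such that a set of $k$ convex polygons tiles the plane if, and only if, it has one of these types. Convexity can be relaxed: a polygon with $n$ corners may have up to $k+\varepsilon n$ reflex corners, where $\varepsilon>0$ depends only on $k$. Thus the theorem applies to arbitrary polygons with a bounded number of sides. It also shows that an undecidability proof with a fixed number of polygons needs a positive proportion of reflex corners.

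The class that we decide contains aperiodic sets, such as the hat~\cite{hat}, so the algorithm is not a search for a periodic tiling. Instead we consider a sequence of sets that tile, whose shapes may degenerate arbitrarily. We take a limit of the combinatorial structures of their tilings, and show that infinitely many members of the sequence can be assembled according to this one limit. The difficulty is to keep the limit locally finite, and we do so by evaluating the tiling of one set on the angles of another. The proof is not effective, and cannot be: the list is not computable from $k$. In particular we obtain no new explicit classification.

Our other two results concern translational tilings. For a fixed number of triangles, FLC is undecidable (Theorem~\ref{thm:flc}). This strengthens the second theorem of~\cite{hlv}, and separates the FLC problem from the domino problem. For a fixed number of tetrahedra, tiling space is undecidable (Theorem~\ref{thm:space}). Undecidability in space is known for a single polycube~\cite{dl3}, whose number of faces grows with the input. In our construction the total number of faces is bounded.

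Several ideas come from earlier work. Averaging angles over a large region is classical~\cite{niven}, and Rao~\cite{rao} uses densities of vertex types to reduce the case of one convex pentagon to finitely many systems of angle equations. The role of straight lines in polygonal tilings goes back to Kenyon~\cite{kenyon}, and we borrow the term \emph{stretch} from~\cite{kpt}. Our gluing argument is a variant of Poincar\'e's polygon theorem. Encoding an input in the length of a bar is in the spirit of~\cite{jr}.

Section~\ref{sec:defs} contains the definitions. The finiteness theorem is proved in Section~\ref{sec:main}, and the two undecidability results in Sections~\ref{sec:flc} and~\ref{sec:space}.

\section{Definitions and settings}\label{sec:defs}

\subsection{Computability and symbolic tilings}

We write $\Sigma^0_1$ for the class of recursively enumerable problems and $\Pi^0_1$ for the class of their complements. Hardness refers to many-one reductions. Shapes given as input have rational vertices.

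A \emph{subshift of finite type} (SFT) is the set of colourings of $\ZZ^2$ by a finite alphabet that avoid finitely many given patterns. A \emph{Wang tile} is a unit square with coloured sides. Wang tiles are placed on $\ZZ^2$ by translation, and adjacent sides must have the same colour. Every SFT can be recoded by Wang tiles, using its allowed blocks of a large enough size as tiles. Sections~\ref{sec:flc} and~\ref{sec:space} use the following result.

\begin{theorem}[\cite{as,drs}]\label{thm:sim}
Let $Y\subseteq\{0,1\}^\ZZ$ be the set of sequences that avoid a recursively enumerable set of words. There are an SFT and a map from its alphabet to $\{0,1\}$ under which the image of the SFT is the set of arrays $(x,y)\mapsto u(x)$ with $u\in Y$.
\end{theorem}

\subsection{Geometric tilings}

\begin{definition}[Shapes and tilings]
A \emph{shape} is a closed topological disk bounded by a polygon, and a \emph{shapeset} $\PP$ is a finite set of shapes. A \emph{$\PP$-tiling} is a covering of the plane by copies of these shapes, called \emph{tiles}, whose interiors are disjoint. We consider three \emph{models}, according to whether copies are taken under translations, under orientation-preserving isometries (the \emph{rotation} model), or under all isometries.
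\end{definition}

A tiling need not use every shape and need not be edge-to-edge. A bounded set meets finitely many tiles, by an area argument. We will use the extension theorem \cite[Theorem~3.8.1]{gs}: if arbitrarily large disks can be covered by non-overlapping tiles, then a tiling is obtained as a limit of such coverings.

A \emph{corner} of a shape is a boundary point $c$ whose interior angle $\alpha(c)\in(0,2\pi)$ differs from $\pi$. It is \emph{reflex} if $\alpha(c)>\pi$. The \emph{side} of $c$ is the segment from $c$ to the next corner counterclockwise. We denote its length by $\ell(c)$ and its direction by $\theta(c)\in\RR/2\pi\ZZ$.

\begin{definition}[Almost convex shapesets]
A shapeset is \emph{$(k,\varepsilon)$-convex} if it has at most $k$ shapes, and each shape has at most $k+\varepsilon n$ reflex corners, where $n$ is its number of corners.
\end{definition}

For all $\varepsilon>0$, this includes the sets of at most $k$ convex polygons, and the sets of arbitrary polygons with at most $k$ sides in total.

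\begin{definition}[FLC]
In the translation model, $\PP$ has \emph{finite local complexity} if, up to translation, finitely many pairs of intersecting tiles appear in $\PP$-tilings.
\end{definition}

\subsection{Types}

\begin{definition}[Type]
A \emph{type} consists of a finite set $C$, partitioned into cyclically ordered \emph{blocks}, and finitely many equations of the forms
\begin{align*}
\textstyle\sum_{c\in C}a_c\,\alpha(c)&=\omega &&\text{with } a\in\NN^C,\ \omega\in\{\pi,2\pi\},\\
\textstyle\sum_{c\in C}b_c\,\ell(c)&=0 &&\text{with } b\in\ZZ^C,\\
\theta(c')-\theta(c)&=\omega &&\text{with } c,c'\in C,\ \omega\in\{0,\pi\}.
\end{align*}
The third form is only used in the translation model. A shapeset $\PP$ \emph{has} the type if each block can be identified with the cyclically ordered corners of a shape of $\PP$ so that the equations hold. In the isometry model, mirror images of the shapes may be used too. A type is \emph{valid} if every shapeset that has it tiles the plane.
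\end{definition}

For example, one block of size four with no equation is a valid type in the rotation model. Notice that there are countably many types.

\section{The domino problem is decidable for boundedly many convex polygons}\label{sec:main}

\begin{theorem}[Main result]\label{thm:main}
Fix a model and an integer $k\geq1$. There are $\varepsilon>0$ and a finite list of valid types such that a $(k,\varepsilon)$-convex shapeset tiles the plane if, and only if, it has a type from the list.
\end{theorem}

The shapes in this statement may have arbitrary real coordinates.

\begin{corollary}\label{cor:main}
Fix a model and an integer $k\geq 1$.
\begin{enumerate}
\item One can decide in polynomial time whether a set of at most $k$ convex polygons tiles the plane. The same holds for sets of arbitrary polygons with at most $k$ sides in total.
\item There is an integer $n_k$ such that, if a set of at most $k$ convex polygons tiles the plane, then so does its subset of polygons with at most $n_k$ sides.
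\item The $k$-gons that tile the plane, convex or not, fall into finitely many types.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first item, the list is part of the algorithm. The number of ways to identify blocks with shapes is bounded in terms of $k$. Each equation on lengths or directions is tested on algebraic numbers of bounded degree. An equation on angles holds if and only if $\prod_c (e^{i\alpha(c)})^{a_c}=e^{i\omega}$ and an approximation of $\sum_c a_c\alpha(c)$ within $1$ lies within $2$ of $\omega$. All these tests take polynomial time. For the second item, let $n_k$ be the largest size of a block in the list. The third item is a special case of the theorem.
\end{proof}

The theorem follows from a compactness property.

\begin{proposition}\label{prop:compact}
In the translation or rotation model, let $(\PP_i)_{i\geq1}$ be shapesets that tile the plane, where $\PP_i$ is $(k,1/i)$-convex. Then infinitely many of them have a common valid type.
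\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The isometry model reduces to the rotation model by adding mirror images and doubling $k$. In the other two models, enumerate the valid types as $V_1,V_2,\dots$ If the theorem fails, then for each $i$ some $(k,1/i)$-convex shapeset $\PP_i$ tiles the plane and has none of the types $V_1,\dots,V_i$. This contradicts Proposition~\ref{prop:compact}.
\end{proof}

We now prove the proposition. We first describe tilings by combinatorial objects that forget all offsets between tiles, and show that such an object suffices to build a tiling. We then construct one as a limit.

\subsection{Gluing schemes}

Consider a tiling, in which each tile is identified with a shape by a motion of the model. A \emph{dart} $x$ is a tile together with one of its corners. Its \emph{label} $\lambda(x)$ is the corresponding corner of the shape. Let $\sigma x$ be the next dart of the same tile counterclockwise, and let $s(x)$ be the oriented side from $x$ to $\sigma x$.

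A \emph{vertex} is a point at which some dart is located, and its \emph{degree} is the number of such darts. The tiles cut a small disk around a vertex $v$ into sectors. Each sector belongs to a dart, except for at most one half-disk, which occurs when $v$ is in the interior of a side. Let $\nu x$ be the next dart counterclockwise around the vertex of $x$, skipping the half-disk if there is one. Both $\sigma$ and $\nu$ are permutations of the darts. Put $\varphi=\nu\circ\sigma$.

We call $x$ \emph{straight} if the sector that follows that of $\sigma x$ counterclockwise is a half-disk, and \emph{turning} otherwise. The side $s(\varphi x)$ starts where $s(x)$ ends. It continues in the same direction when $x$ is straight, and runs back along $s(x)$ when $x$ is turning. Cut each $\varphi$-orbit just after each of its turning darts, and call the pieces \emph{banks}. The \emph{length} of a bank is the sum of $\ell(\lambda(x))$ over its darts.

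\begin{lemma}\label{lem:stretch}
In a tiling, a $\varphi$-orbit contains at most two turning darts. A finite orbit contains exactly two, and its two banks have the same length.
\end{lemma}

\begin{proof}
Let $x$ be a dart, and take the union of the relative interiors of all sides that lie on the line through $s(x)$. The \emph{stretch} of $x$ is the component $J$ of this union that meets $s(x)$. It is an open interval, possibly unbounded. The tiles along $J$ on its left subdivide it into sides, and so do the tiles on its right. These two rows of sides have opposite orientations.

If a side $s(y)$ of one row ends at a point of $J$, then this point is interior to a side of the other row, so $y$ is straight. If $s(y)$ ends at an endpoint of $J$, then this point is interior to no side on the line, so $y$ is turning. Hence $\varphi$ follows one row and passes to the other exactly at the endpoints of $J$. The orbit is finite if and only if $J$ is bounded, and then both banks have the length of $J$.
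\end{proof}

\begin{definition}[Gluing scheme]\label{def:scheme}
Let $C$ be a finite set partitioned into cyclically ordered blocks. A \emph{gluing scheme} over $C$ is a nonempty countable set of darts, with two permutations $\sigma,\nu$, a labelling $\lambda$ by elements of $C$, and a partition into straight and turning darts. With $\varphi=\nu\circ\sigma$, we require that:
\begin{enumerate}
\item $\lambda$ maps each $\sigma$-orbit bijectively onto a block and respects the cyclic order;
\item each $\nu$-orbit is finite and contains at most one dart $\sigma x$ with $x$ straight; we call the orbit \emph{flat} if it contains one;
\item each $\varphi$-orbit is either finite with exactly two turning darts, or infinite with none.
\end{enumerate}
The \emph{equations} of the scheme are the following.
\begin{itemize}
\item The angles $\alpha(\lambda(x))$ in a $\nu$-orbit add up to $\pi$ if it is flat, and to $2\pi$ otherwise.
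\item The two banks of a finite $\varphi$-orbit have the same length.
\item In the translation model, $\theta(\lambda(\varphi x))-\theta(\lambda(x))$ is $0$ if $x$ is straight and $\pi$ if $x$ is turning.
\end{itemize}
\end{definition}

A scheme does not record how the sides of two opposite banks are interleaved. Two solutions of its equations may therefore give tilings with different adjacencies.

\subsection{From a scheme to a tiling}

\begin{lemma}\label{lem:realise}
Suppose that the blocks of $C$ are identified with shapes that satisfy all the equations of a gluing scheme over $C$. Then these shapes tile the plane.
\end{lemma}

\begin{proof}
\emph{Construction of a surface.} Take one copy of the appropriate shape for each $\sigma$-orbit, so that each dart $x$ has a side $s(x)$. Join the sides of each bank end to end, and call the joining points \emph{junctions}. The two banks of a finite $\varphi$-orbit become segments of equal length, and we identify them by the isometry that reverses their orientations. An infinite orbit becomes a line, along which we attach a half-plane. Let $S$ be the resulting space. Finitely many pieces meet at each point, and their orientations agree.

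Choose $\rho>0$ smaller than every side length, such that the disk of radius $\rho$ around any corner meets its shape in a sector. When $x$ is turning, the end of $s(x)$ is glued to the beginning of $s(\varphi x)$. In other words, the sector of $\sigma x$ is glued to that of $\nu\sigma x$ along a radius. By the angle equations, the sectors of a $\nu$-orbit that is not flat form a Euclidean disk of radius $\rho$. Those of a flat orbit form a half-disk of radius $\rho$, centred at a junction, with its diameter on the bank of that junction. Every junction arises in this way.

\emph{The surface is flat and complete.} Say that $p\in S$ has \emph{clearance} $r$ if some local isometry from the open Euclidean disk of radius $r$ to $S$ sends the centre to $p$. We show that all points have a common positive clearance.

For $\delta>0$, choose $0<h(\delta)\leq\min(\delta,\rho/2)$ with the following property. In every shape, a point of a side at distance at least $\min(\delta,\rho/2)$ from both endpoints of that side is the centre of a half-disk of radius $h(\delta)$ in the shape. Let $p$ be a point of a bank at distance at least $\delta$ from the ends of the bank. Then the tiles on the side of this bank provide a half-disk of radius $h(\delta)$ centred at $p$. Indeed, if $p$ is within $\rho/2$ of a junction, we find it inside the half-disk of that junction, and otherwise we find it in a single tile. The same holds for the opposite bank or half-plane. So $p$ has clearance $h(\delta)$.

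A junction is at distance at least $\rho$ from the ends of its bank. Hence every corner, whether its orbit is flat or not, has clearance $h(\rho)$. The ends of banks are corners. By distinguishing whether or not a point of a bank is within $h(\rho)/2$ of an end, we see that it has clearance $\rho'=h(h(\rho)/2)$. Finally, any point of $S$ is either within $\rho'/2$ of a bank, or the centre of a disk of radius $\rho'/2$ in one piece. So all points have clearance $\rho'/2$.

\emph{Unfolding.} It follows that $S$ is a flat surface without boundary in which geodesics extend indefinitely. By the Killing--Hopf theorem, a connected component of $S$ admits a locally isometric covering by $\RR^2$, which we choose to preserve orientation. The pieces of $S$ are simply connected, so they lift to a tiling of $\RR^2$ by rotated copies of the shapes and by half-planes. At least one shape occurs. Half-planes with disjoint interiors have parallel boundaries, and there are at most two of them. The copies of the shapes therefore tile the plane, a half-plane, or a strip of positive width.

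In the translation model, the direction equations show that consecutive tiles along a lifted $\varphi$-orbit are rotated by the same angle. Hence so are any two tiles that share a segment. As the tiled region is convex, all tiles are rotated by the same angle, and we rotate the plane to make this angle zero.

If the region is a strip, its translates tile the plane. If it is a half-plane, we apply the extension theorem.
\end{proof}

\subsection{Almost all darts are regular}

Let $(\PP_i)$ be as in Proposition~\ref{prop:compact}. Passing to a subsequence preserves the hypothesis, and we do so twice.

First, number the shapes of each $\PP_i$. We may assume that their number is constant, and that for each $t$ the number of corners of the $t$-th shape is either constant or tends to infinity. Call the shape \emph{small} or \emph{large} accordingly. The corners of the small shapes are indexed by a fixed set $C$, partitioned into blocks. Let $\alpha_i\in(0,2\pi)^C$ be their angles in $\PP_i$. Some of these angles may tend to $0$.

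A \emph{signature} is a triple $\tau=(a,b,\omega)\in\NN^C\times\NN\times\{\pi,2\pi\}$ whose \emph{degree} $\deg\tau=b+\sum_c a_c$ is positive. A vertex has this signature if it carries $a_c$ darts labelled $c$ for each $c\in C$ and $b$ darts of large shapes, and if the angles of all its darts add up to $\omega$. For $\beta\in(0,2\pi)^C$, define the \emph{excess}
\[
e_\beta(\tau)=\sum_{c\in C}a_c\,\beta(c)+b\pi-\omega .
\]
The excess of a vertex is that of its signature. At a vertex $v$ of a $\PP_i$-tiling, writing $\alpha(x)$ for the angle of a dart $x$, we have
\begin{equation}\label{eq:true}
e_{\alpha_i}(v)=\sum_{x\text{ dart of a large shape at }v}\bigl(\pi-\alpha(x)\bigr).
\end{equation}

Second, there are countably many signatures. By a diagonal extraction we may assume that, for each $\tau$, the sign of $e_{\alpha_i}(\tau)$ is eventually constant. We call $\tau$ \emph{positive}, \emph{null} or \emph{negative} accordingly.

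\begin{lemma}\label{lem:beta}
There is an index $j$ such that $e_{\alpha_j}$ is zero on all null signatures and positive on all positive signatures.
\end{lemma}

\begin{proof}
Fix $\omega$ and order the pairs $(a,b)$ coordinatewise. Each $e_{\alpha_i}$ is strictly increasing, so the null signatures form an antichain. By Dickson's lemma, every subset of $\NN^C\times\NN$ has finitely many minimal elements. There are therefore finitely many null signatures and finitely many minimal positive ones. Take $j$ large enough for all of these to have reached their eventual sign.
\end{proof}

From now on $\beta=\alpha_j$ is fixed, while $i$ tends to infinity. Let $\mu>0$ be the minimum of $\pi$ and of the entries of $\beta$, and let $D=4\pi/\mu$. A vertex is \emph{regular} if it has degree at most $D$ and carries no dart of a large shape. A dart is regular if its vertex is.

For each $i$, choose a $\PP_i$-tiling $T_i$, and let $\delta_i$ be the largest diameter of a shape of $\PP_i$. In $T_i$, the number of darts in a square grows quadratically with its side, and the number within a fixed distance of its boundary grows at most linearly. We may thus choose a square $Q_i$, containing $N_i>0$ darts, such that
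\begin{equation}\label{eq:window}
\text{at most $N_i/i$ darts of $T_i$ lie within distance $i\delta_i$ of $\partial Q_i$.}
\end{equation}

\begin{lemma}\label{lem:regular}
The number of darts in $Q_i$ that are not regular is $o(N_i)$.
\end{lemma}

\begin{proof}
We estimate $E_i=\sum_{v\in Q_i}e_\beta(v)$ in two ways, where the sum is over the vertices of $T_i$.

\emph{Summing by tiles.} Put $\hat\beta(x)=\beta(\lambda(x))$ for a dart of a small shape, and $\hat\beta(x)=\pi$ for a dart of a large shape. Then
\[
E_i=\sum_{x\text{ dart in }Q_i}\bigl(\hat\beta(x)-\alpha(x)\bigr).
\]
A small tile inside $Q_i$ contributes $0$, because polygons with the same number of corners have the same angle sum. A large tile inside $Q_i$ contributes $2\pi$. There are $o(N_i)$ such tiles, since their numbers of corners tend to infinity. The tiles that meet $\partial Q_i$ have $o(N_i)$ darts by~\eqref{eq:window}, and each term has absolute value at most $2\pi$. Hence $E_i=o(N_i)$.

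\emph{Summing by vertices.} If $\deg\tau>D$, then $e_\beta(\tau)\geq\mu\deg\tau-2\pi\geq\frac\mu2\deg\tau$. Finitely many signatures have degree at most $D$. By Lemma~\ref{lem:beta} there is therefore $\kappa>0$, independent of $i$, such that
\[
e_\beta(\tau)\geq\kappa\deg\tau\qquad\text{whenever $\tau$ is positive or $\deg\tau>D$.}
\]
Let $i$ be so large that $e_{\alpha_i}$ has its eventual sign on all signatures of degree at most $D$.

A regular vertex has a null signature by~\eqref{eq:true}, so it contributes $0$ to $E_i$. Call a vertex \emph{exceptional} if it has degree at most $D$ and carries a reflex dart of a large shape. A vertex $v$ that is neither regular nor exceptional has degree more than $D$, or else has a positive signature by~\eqref{eq:true}. It contributes at least $\kappa\deg v$. An exceptional vertex contributes at least $-2\pi\geq\kappa\deg v-(2\pi+\kappa D)$.

In a shape of $\PP_i$ with $n$ corners, the proportion of reflex corners is at most $k/n+1/i$. For large shapes this tends to $0$, so by~\eqref{eq:window} there are $o(N_i)$ exceptional vertices in $Q_i$. Altogether,
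\[
\kappa\sum_{v\in Q_i\text{ not regular}}\deg v\ \leq\ E_i+o(N_i)=o(N_i).\qedhere
\]
\end{proof}

In particular $C$ is not empty.

\subsection{The limit scheme}

Lemma~\ref{lem:regular} controls the orbits of $\sigma$ and $\nu$. We must also stay away from the ends of long stretches, which would become half-lines in the limit.

Join each dart $x$ to $\sigma^{\pm1}x$ and $\nu^{\pm1}x$, and call the resulting graph distance the \emph{dart distance}. A ball of radius $t$ has at most $5^t$ darts, and in $T_i$ they lie within Euclidean distance $t\delta_i$ of its centre. Put $L_t=10^{t+2}$. A dart $x$ is \emph{$R$-good} if, for all $t\leq R$, every dart $y$ within dart distance $t$ of $x$ satisfies two conditions:
\begin{itemize}
\item $y$ is regular;
\item if $y$ is turning, its $\varphi$-orbit has at most $L_t$ elements.
\end{itemize}

\begin{lemma}\label{lem:good}
For every $R$ and all sufficiently large $i$, the tiling $T_i$ has an $R$-good dart.
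\end{lemma}

\begin{proof}
Let $L\leq i$. Consider the turning darts $y$ in $Q_i$ whose $\varphi$-orbit has more than $L$ elements. For each of them, $y,\varphi y,\dots,\varphi^Ly$ are distinct and lie within distance $i\delta_i$ of $Q_i$. By~\eqref{eq:window}, at most $2N_i$ darts lie there. By Lemma~\ref{lem:stretch}, each of these darts appears in at most two such lists. So there are at most $4N_i/L$ darts $y$.

Let $i\geq L_R$. Among the darts in $Q_i$, discard the $o(N_i)$ that are within Euclidean distance $R\delta_i$ of $\partial Q_i$. The balls of radius $R$ around the others are in $Q_i$. By Lemma~\ref{lem:regular}, the first condition fails for at most $5^R\cdot o(N_i)$ centres. The second fails for at most
\[
\sum_{t\geq0}5^t\cdot\frac{4N_i}{L_t}=\frac{2}{25}N_i
\]
centres. When $i$ is large, some centre remains.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
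Choose increasing indices $i(R)$ and an $R$-good dart $x_R$ in $T_{i(R)}$. For $t\leq R$, view the ball of radius $t$ around $x_R$ as a rooted graph. Its arcs are marked $\sigma$ or $\nu$, and its darts are labelled in $C$ and marked straight or turning. For each $t$ there are finitely many such graphs. Hence there is an infinite set $I$ of values of $R$ along which, for every $t$, the ball of radius $t$ is eventually constant.

Let $\Omega$ be the union of these limit balls. It carries two permutations $\sigma,\nu$, labels and marks. Each finite part of $\Omega$ has a copy near $x_R$ for all large $R\in I$.

We check that $\Omega$ is a gluing scheme. The orbits of regular darts under $\sigma$ and $\nu$ have bounded size. So the $\sigma$-orbits and $\nu$-orbits of $\Omega$ are copies of orbits in tilings, which gives the first two conditions of Definition~\ref{def:scheme}. A turning dart at distance $t$ from the root has a $\varphi$-orbit of size at most $L_t$, so infinite orbits have no turning dart. A finite $\varphi$-orbit is a copy of a finite orbit in a tiling, and has two turning darts by Lemma~\ref{lem:stretch}.

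Each equation of $\Omega$ is read on a finite part of $\Omega$. It is therefore satisfied by the small shapes of $\PP_{i(R)}$ for all large $R\in I$; for lengths, this is Lemma~\ref{lem:stretch}. There are finitely many distinct angle equations, as degrees are at most $D$, and finitely many direction equations. The length equations span a subspace of $\QQ^C$, so finitely many of them imply all the others.

Thus the equations of $\Omega$ are equivalent to a finite subsystem, which is a type. This type is valid by Lemma~\ref{lem:realise}, and $\PP_{i(R)}$ has it for all large $R\in I$.
\end{proof}

\begin{remark}[Sharpness]
No algorithm computes the list of Theorem~\ref{thm:main} from $k$, since it would decide the domino problem for all polygons. Corollary~\ref{cor:main} is therefore necessarily non-uniform. Neither hypothesis of the theorem can be dropped: the problem is undecidable for unboundedly many convex polygons~\cite{dz}, and for boundedly many arbitrary polygons~\cite{ollinger,dl}.
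\end{remark}

\section{Finite local complexity is undecidable for boundedly many triangles}\label{sec:flc}

In this section and the next one, tiles are placed by translation.

\begin{theorem}\label{thm:flc}
There is an integer $k$ such that the following problem is $\Sigma^0_1$-hard, and hence undecidable.
\begin{description}
\item[Input:] a set of at most $k$ triangles that tiles the plane.
\item[Output:] does it have finite local complexity?
\end{description}
\end{theorem}

We use one fixed Wang tileset, together with a shape whose length is the input. We then cut all shapes into triangles. The first two lemmas also serve in Section~\ref{sec:space}.

\subsection{A fixed tileset}

Fix a $\Sigma^0_1$-complete set $K$ of integers $N\geq2$, and let $w_N$ be the word $10^{N-1}1$.

\begin{lemma}\label{lem:wang}
There is a Wang tileset $W$, with a bit attached to each tile, that tiles the plane and satisfies the following for all $N\geq2$.
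\begin{enumerate}
\item If $N\notin K$, some $W$-tiling has bit $1$ exactly at the positions $(x,y)$ where $N$ divides $x-y$.
\item If $N\in K$, then $w_N$ appears in no row of a $W$-tiling of the quadrant $\NN^2$, and hence in no row of a $W$-tiling of the plane.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:sim} to the set $Y$ of sequences that avoid $w_N$ for all $N\in K$. After a linear change of coordinates in $\ZZ^2$, the arrays of bits are $(x,y)\mapsto u(x-y)$ with $u\in Y$. Add the redundant rule that the bits at $(x,y)$ and $(x+1,y+1)$ are equal, and recode by Wang tiles. The zero sequence is in $Y$, and so is the indicator of $N\ZZ$ when $N\notin K$.

If $w_N$ appears in a tiling of the quadrant, the added rule reproduces it at all translates by $(t,t)$ with $t\geq0$. By compactness it appears in a tiling of the plane, so $N\notin K$.
\end{proof}

\subsection{Cutting shapes into simplices}

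In $\RR^3$, a shape is a compact connected polyhedral $3$-manifold with boundary. We use the following observation twice.

\begin{lemma}\label{lem:triangle}
In a tiling of $\RR^3$, suppose that all faces of tiles that lie in a plane $\Pi$ are translates of one triangle. Then each of them coincides with a face of a tile on the other side of $\Pi$.
\end{lemma}

\begin{proof}
The faces that bound a tile on one side of $\Pi$ and those that bound a tile on the other side have the same union. Two translates of a triangle with disjoint interiors share no segment. So, for both families, the open triangles are exactly the components of the interior of this union.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $\PP$ be a set of rational shapes in $\RR^d$, $d\in\{2,3\}$, given with rational triangulations that have $m$ simplices of dimension $d$ in total. One can compute a subdivision of these shapes into at most $(d+1)!\,m$ rational simplices, such that the tilings by these simplices are exactly the subdivided $\PP$-tilings.
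\end{lemma}

\begin{proof}
Subdivide at the barycentre $\hat s$ of every simplex $s$ that is not contained in the boundary, by decreasing dimension. A new simplex is spanned by a possibly empty boundary simplex $b$ and by interior vertices $\hat s_1,\dots,\hat s_r$, where $b\subset s_1\subset\dots\subset s_r$. Call the simplices of dimension $d-1$ \emph{facets}. A facet is \emph{inner} if $r\geq1$; the others lie in the boundary.

We move the interior vertices slightly, so that no inner facet $F$ is parallel to any other facet $F'$ of any shape. Parallelism is an algebraic condition on these vertices, so it is enough to check that it does not hold identically. This is clear if one of $F,F'$ has an interior vertex that the other lacks. Otherwise their boundary parts $b\neq b'$ are faces of the same simplex $s_1$, and contain at least $d-r+1$ affinely independent points together. With $r$ generic points they span $\RR^d$, so $F$ and $F'$, which intersect, are not parallel. A suitable rational perturbation is found by search.

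We claim that in any tiling by the simplices, each copy of an inner facet is shared with the intended neighbouring simplex. For $d=3$ this is Lemma~\ref{lem:triangle}. For $d=2$, an inner edge has an interior endpoint $w$. Turn around the corresponding vertex of the tiling, in both directions. Since the edges at $w$ have unique directions, each dart that we meet is the next one in the star of $w$. We cannot meet a half-disk, because two distinct edges at $w$ would then be parallel. So the whole star of $w$ is present.

Any two simplices of a shape are linked by a chain of inner facets. Hence each tile belongs to a unique complete copy of its shape.
\end{proof}

\subsection{The reduction}

Let $N\geq2$ and $h=(N+1,1-N)$. A \emph{key} is a small triangle based in the middle of a unit segment. It is added as a \emph{bump} to the top or right side of a shape, or removed as a \emph{dent} from the bottom or left side. Choose one key for each colour of horizontal sides in $W$, one for each colour of vertical sides, and one more horizontal key $\ast$. Choose them so that their slanted sides are pairwise non-parallel, and not parallel to the axes or to $h$.

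Our first family consists of the following shapes.
\begin{description}
\item[Squares.] Each tile of $W$ gives a unit square with the keys of its four colours. We add variants in which the left side, the bottom side, or both are modified. A modified left side is plain. A modified bottom side is plain if the bit of the tile is $0$, and has the dent $\ast$ if the bit is $1$.
\item[The ramp.] This is the triangle with vertices $(0,0)$, $(N+1,0)$ and $h$, with a bump $\ast$ on the first and on the last unit segment of its top side.
\end{description}

Let $A$ be a rational linear involution that fixes $h$ and exchanges the two sides of the line $\RR h$. The second family is the image of the first under $A$. For all but finitely many such $A$, no side in the second family is parallel to a side in the first, apart from the two hypotenuses along $h$. We choose $A$ in this way, and let $\PP_N$ be the union of the two families. Its total number of sides does not depend on $N$.

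In a $\PP_N$-tiling, \emph{keys match exactly}. Indeed, consider a slanted side of a dent. Near the reflex corner of the dent, it runs along a side of another tile. That side cannot extend beyond the reflex corner, so it ends there. Its direction shows that it belongs to a bump with the same key, and this bump fills the dent. Conversely, a side of a bump runs along a side of some dent, and the bump is then the one that fills this dent.

\begin{lemma}
If $N\notin K$, then $\PP_N$ does not have FLC.
\end{lemma}

\begin{proof}
Place a ramp at $jh$ for each $j\in\ZZ$. The ramps form a staircase above the line $\RR h$. On the unit cells that rest on the $j$-th ramp, $x-y$ goes from $2jN$ to $2jN+N$. So the tiling of Lemma~\ref{lem:wang} reads $w_N$ on each step, and the region above the staircase can be tiled by squares, using the modified sides along the ramps. This tiles a half-plane. Its image under $A$ tiles the opposite half-plane, and can be shifted by any real multiple of $h$. We obtain infinitely many pairs of adjacent tiles.
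\end{proof}

\begin{lemma}
If $N\in K$, then $\PP_N$ has FLC.
\end{lemma}

\begin{proof}
Suppose that a tiling contains a ramp of the first family, placed at the origin. Its bumps force squares with bit $1$ at $(0,0)$ and $(N,0)$. Every square forces matching squares above it and on its right. So the quadrant is filled with squares that form a $W$-tiling.

The squares at $(x,0)$ with $0<x<N$ rest on the plain part of the ramp. They have no dent at the bottom, since a tile whose bump fills it would overlap the ramp. Their bit is therefore $0$, and the bottom row starts with $w_N$. This contradicts Lemma~\ref{lem:wang}. By applying $A$, we see that ramps of the second family do not occur either.

Now take a square of the first family in a tiling. It has no dent $\ast$, as there is no ramp. If its bottom side were plain, it would run along the top side of another square of this family. But such a top side is entirely covered by a square with a dent. In the same way, its left side is not plain. So every square has four matching neighbours, and the tiling is a $W$-tiling on a translate of the unit grid. The other tilings are the images of these under $A$, and FLC follows.
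\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flc}]
The set $\PP_N$ tiles the plane because $W$ does, and it has FLC if and only if $N\in K$. Triangulate its shapes by diagonals and apply Lemma~\ref{lem:cut}. The number of triangles is bounded independently of $N$, and subdividing does not affect FLC.
\end{proof}

\section{The domino problem is undecidable for boundedly many tetrahedra}\label{sec:space}

In Lemma~\ref{lem:realise}, an infinitely long straight side costs nothing: we attach a half-plane to it and discard this half-plane afterwards. In space, a long bar leaves behind a tunnel, which cannot be discarded in this way.

\begin{theorem}\label{thm:space}
There is an integer $k$ such that deciding whether translates of at most $k$ given tetrahedra tile $\RR^3$ is $\Pi^0_1$-hard, and hence undecidable.
\end{theorem}

\begin{proof}
A key is now a small tetrahedron, which is added to a face as a bump or removed from a face as a dent. We choose the slanted faces of all keys pairwise non-parallel, and not parallel to the coordinate planes. By Lemma~\ref{lem:triangle}, keys match exactly in every tiling.

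Each tile of $W$ gives a \emph{cube} $[0,1]^3$, with bumps on the faces $x=1$, $y=1$, $z=1$ and dents on the opposite faces. The keys in the directions $x$ and $y$ encode the colours of the tile, and one fixed key is used in the direction $z$. Let $B\subset(0,1)^2$ be a small square such that $[0,1]\times B$ is disjoint from all these keys.
\begin{itemize}
\item If the bit of the tile is $0$, drill the tunnel $[0,1]\times B$ through the cube.
\item If the bit is $1$, carve two more dents, with two new keys, in $\{0\}\times B$ and $\{1\}\times B$.
\end{itemize}
All keys and tunnels are small, so each cube has volume more than $1/2$. Given $N\geq2$, we add the \emph{bar} $[1,N]\times B$. It has a bump at each end, which fits the new dent of a cube with bit $1$ placed at $(0,0,0)$ or at $(N,0,0)$ respectively.

If $N\notin K$, use the tiling of Lemma~\ref{lem:wang} in every horizontal layer. In each row the cubes with bit $1$ are $N$ apart, and bars fill the tunnels between them. So the shapes tile space.

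Conversely, consider a tiling. It contains a cube, since the bumps of a bar must be matched. The keys extend this cube to a full lattice of cubes, in which every horizontal layer is a $W$-tiling. There is no other cube, because a second lattice would again fill more than half of space. The tunnels and the new dents must be filled, so the tiling contains a bar. The ends of the bar are attached to two cubes of a row that have bit $1$ and are $N$ apart. The bar passes through the cubes between them, which therefore have bit $0$. Thus $w_N$ appears in a $W$-tiling, and $N\notin K$.

The cubes do not depend on $N$, and the bar can be triangulated with a number of tetrahedra that does not depend on $N$. Lemma~\ref{lem:cut} concludes the proof.
\end{proof}

\begin{remark}[Open cases]
These tilings of space are not face-to-face. We do not know whether Theorem~\ref{thm:main} has an analogue for face-to-face tilings of $\RR^3$ by polyhedra with boundedly many faces. In the plane, the list of types for two convex polygons is finite, but our proof gives no bound on its length, nor on the number $n_2$ of Corollary~\ref{cor:main}.
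\end{remark}

\end{document}
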